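# Sampling Arborescences and Eulerian Tours in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample an exactly uniform Eulerian tour of a directed Eulerian multigraph with $m$ arcs in expected time $m\log^{O(1)}m$. The best previous bound for sparse graphs was $\widetilde O(m^{3/2})$, for approximate sampling. More generally, we sample a random arborescence of any weighted digraph exactly, in expected time $m\log^{O(1)}(m\tau)$, where $\tau$ is the maximum expected hitting time of the root. The algorithm extends the multilevel shortcutting of random walks of Mądry, Straszak and Tarnawski to non-reversible chains.

## 1. Introduction

Consider a directed multigraph with $n$ vertices, $m$ arcs, positive arc weights $w$, and a root $r$ reachable from every vertex. An *arborescence* is an acyclic choice of one outgoing arc at every vertex other than $r$. A *random arborescence* takes the value $T$ with probability proportional to $\prod_{e\in T}w(e)$. By the BEST theorem [AB51], sampling a uniform Eulerian tour of a digraph reduces to sampling an arborescence.

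### Previous results

For undirected graphs the problem is that of sampling a spanning tree.

- Kelner and Mądry [KM09] obtained time $\widetilde O(m\sqrt n)$, and Mądry, Straszak and Tarnawski [MST15] obtained $\widetilde O(m^{4/3})$, for unweighted graphs.
- Schild [Sch18] gave an exact sampler with time $m^{1+o(1)}(w_{\max}/w_{\min})^{o(1)}$.
- Anari, Liu, Oveis Gharan, Vinzant and Vuong [ALOVV21] gave an approximate sampler with nearly linear time.

Much less was known for directed graphs.

- Determinant methods take $O(n^\omega)$ arithmetic operations, where $\omega$ is the matrix multiplication exponent [CMN96].
- Random-walk methods [KMUW96, Wil96] take time governed by cover or hitting times. In the worst case this is of order $mn$ even for unweighted Eulerian digraphs.
- Anari, Hu, Saberi and Schild [AHSS21] gave a parallel sampler. They pointed out that no almost-linear-time algorithm for arborescences was known.
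- Anari [Ana26] recently sampled Eulerian tours within total variation distance $\epsilon$ in time $m^{3/2}\log^{O(1)}(m/\epsilon)$, using a Markov chain on tours.

### New results

The random walk leaves each vertex along an arc chosen with probability proportional to its weight. Let $\tau$ be the maximum, over starting vertices, of its expected time to reach $r$. As in the directed Laplacian solvers that we call, arithmetic operations have unit cost.

**Theorem 1.** A random arborescence can be sampled exactly in expected time $m\log^{O(1)}(2m\tau)$. The algorithm does not need to know $\tau$.

**Corollary 2.** The following can be sampled exactly, in the stated expected time.

1. A uniform Eulerian tour of any strongly connected Eulerian directed multigraph, in time $m\log^{O(1)}(2m)$.
2. A random arborescence of a weighted Eulerian digraph, and in particular a random spanning tree of a weighted undirected graph, in time $m\log^{O(1)}(2m\,w_{\max}/w_{\min})$.
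3. The loop-erased random walk from any vertex to $r$, in any weighted digraph, in time $m\log^{O(1)}(2m\tau)$.

Part 1 is optimal up to logarithmic factors. Part 2 also improves Schild's bound for exact sampling in undirected graphs.

Theorem 1 gives almost-linear time whenever $\log\tau=m^{o(1)}$. It does not give almost-linear time on non-Eulerian digraphs with exponentially large hitting times. The nearly-linear-time algorithms for computing hitting probabilities have the same kind of dependence on conditioning [CKK+18, AJSS19].

### Method and credit

The starting point is the idea of [MST15]. Choose regions according to the electrical geometry of the walk, and jump over them using a linear solver. Organize the regions into levels, with size about $m/2^j$ at level $j$, and reveal the tree in stages. Three ingredients make this work for directed graphs.

1. **A tree of walks (Section 3).** We keep an arborescence on a growing set of terminals, each of whose arcs is a walk in the original graph. A cutting rule inserts one terminal and preserves the law. The underlying Markov chain never changes.
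2. **Regions for arbitrary chains (Section 4).** Level sets of hitting probabilities replace effective resistance balls.
3. **Lazy refinement (Sections 5 and 6).** A walk is stored as a list of unrevealed pieces, each confined to an intersection of regions. Only surviving pieces are refined. The costs of the levels therefore add rather than multiply.

Using one solve per jump, and defining regions by harmonic measure, are ideas of Schild [Sch18]. Conditioned walks are refined hierarchically in [AHSS21]. The cutting rule is related to Cao's partial loop erasure of a single walk [Cao22]. Exact sampling from approximate probabilities is an idea of Propp, described in [MST15].

## 2. Preliminaries

**Reduction to out-degree two.** Delete the arcs leaving $r$, and normalize the weights at every other vertex to transition probabilities. This does not change the law of the arborescence.

Replace the $d$ arcs leaving $v$ by a balanced binary out-tree rooted at $v$, with $d$ new leaves. Each leaf has a single arc, to the head of the corresponding original arc. Choose the branching probabilities so that each leaf is reached with the probability of its original arc.

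A choice of out-arcs in the new graph selects one original arc at each $v$. It is acyclic exactly when the selected arcs are. The choices at unused tree vertices have total weight one. So a random arborescence of the new graph projects to a random arborescence of the old one.

The new graph has $O(m)$ vertices, no loops or parallel arcs, and maximum hitting time $\tau'=O(\tau\log 2m)$. We work with it from now on.

**Notation.** Let $V$ be the set of non-root vertices, in a fixed order, and now write $n=|V|\ge2$. Let $P$ be the transition matrix. The *weight* of a walk is the product of its transition probabilities.

Let $\kappa\ge\tau'$ be a known bound and put $L=\lceil\log_2(n\kappa)\rceil$. We write $\widetilde O(f)$ for $f\cdot L^{O(1)}$. "With high probability" (whp) means with probability at least $1-2^{-cL}$, for any prescribed constant $c$.

For $D\subseteq V$, let $G_D=(I-P_{D,D})^{-1}$ be the Green function of the walk killed on leaving $D$. Then
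$$H_D(x,y)=G_D(x,y)/G_D(y,y)$$
is the probability that the walk from $x$ visits $y$ before leaving $D$, with time zero included. Both $G_D$ and $H_D$ increase with $D$. For $y\in B\subseteq D$, the strong Markov property gives
$$\Pr_y[\text{the walk leaves }B\text{, then revisits }y\text{ before leaving }D]=1-\frac{G_B(y,y)}{G_D(y,y)}.\tag{1}$$

**The solver.** We use [AJSS19, Theorem 2], with the nearly-linear-time solver of [CKK+18] as its subroutine.

> Let $M=I-Q$, where $Q$ is a nonnegative $d\times d$ matrix with $O(d)$ nonzero entries and spectral radius less than one. Let $K\ge\max(\|M^{-1}\|_1,\|M^{-1}\|_\infty)$. Given $b$ and $\epsilon$, one can compute in time $d\log^{O(1)}(2dK/\epsilon)$ a vector $x$ that satisfies $\|Mx-b\|_2\le\epsilon\|b\|_2$ with probability at least $1/2$.

We have $\|G_D\|_\infty\le\kappa$ and $\|G_D\|_1\le n\kappa$. We check the residual and repeat on failure. So if $\|b\|_\infty\le2^{O(L)}$, we can compute $G_Db$ or $G_D^{\mathsf T}b$ with *guaranteed* entrywise error $2^{-k}$ in expected time $(1+|D|)(L+k)^{O(1)}$. We call this a *solve on $D$*.

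**Finding $\kappa$.** Try $\kappa=2^{2^i}$ for $i=1,2,\dots$. For each guess, run the solver $O(\log\kappa)$ times on $(I-P_{V,V})x=\mathbf 1$ with $K=n\kappa$, stopping each run at its time bound. Accept if some output has residual at most $1/2$ in every entry and $\|x\|_\infty\le\kappa/2$.

The residual condition implies $\frac12G_V\mathbf 1\le x\le\frac32G_V\mathbf 1$. Hence an accepted guess is valid, and a guess $\kappa\ge3\tau'$ is accepted with probability at least $1-1/\kappa$. It follows that $\mathbb E[L^c]=O(\log^c(2m\tau))$ for every constant $c$. So it suffices to give a sampler with expected time $\widetilde O(n)$.

## 3. Growing a tree of walks

Let $A\subseteq V$. An *$A$-system* is a family of walks $(\omega_a)_{a\in A}$ such that:

- $\omega_a$ starts at $a$, and ends at the first positive time at which it is in $A\cup\{r\}$;
- the pointers $a\mapsto\operatorname{end}(\omega_a)$ contain no cycle, including no fixed point.

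Let $\nu_A$ give each $A$-system probability proportional to the product of the weights of its walks. The law $\nu_\emptyset$ is trivial, and $\nu_V$ is the law of a random arborescence.

For $v\in V\setminus A$, define the following operation on $A$-systems.

**Insert$(v)$.** Let $S=\{a\in A:\omega_a\text{ visits }v\}$.

1. If $S=\emptyset$, let $\rho$ be a fresh random walk from $v$, stopped on reaching $A\cup\{r\}$.
2. If $S\neq\emptyset$, follow the pointers from $\min S$ to $r$. Let $a^*$ be the last member of $S$ on this path, and let $\rho=\omega_{a^*}$.
3. Let $\omega_v$ be the part of $\rho$ from its last visit to $v$ onwards.
4. For every $a\in S$, truncate $\omega_a$ at its first visit to $v$.

**Lemma 3.** Insert$(v)$ transforms $\nu_A$ into $\nu_{A\cup\{v\}}$.

*Proof.* Consider families $\alpha=(\alpha_a)_{a\in A}$ in which $\alpha_a$ starts at $a$ and ends at its first positive-time visit to $A\cup\{v,r\}$, and whose pointers contain no cycle. An $A$-system gives such a family by truncation at $v$. An $(A\cup\{v\})$-system gives one by omitting $\omega_v$.

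Fix $\alpha$, and let $P(\alpha)$ be its weight. Let $S$ be the set of $a$ for which $\alpha_a$ ends at $v$. Partition $A\cup\{r\}$ into blocks indexed by $S\cup\{r\}$, by following pointers until a member of $S\cup\{r\}$ is reached. Let $q_c$ be the probability that the walk from $v$ first enters $A\cup\{r\}$ in the block of $c$. Then $\sum_cq_c=1$. Put $g=G_{V\setminus A}(v,v)$.

*Extensions of $\alpha$ to an $(A\cup\{v\})$-system.* We must add a walk from $v$ that does not return to $v$ and first enters $A\cup\{r\}$ in the block of $r$. By decomposition at the last visit to $v$, these walks have total weight $q_r/g$. So the extensions have total weight $P(\alpha)q_r/g$.

*Extensions of $\alpha$ to an $A$-system.* For each $a\in S$ we must append a walk $\rho_a$ from $v$, stopped on reaching $A\cup\{r\}$. Let $f(a)$ index the block in which it ends. The result is an $A$-system exactly when $f:S\to S\cup\{r\}$ has no cycle. For $S\ne\emptyset$, the weighted Cayley formula gives
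$$\sum_{f\text{ acyclic}}\ \prod_{a\in S}q_{f(a)}=q_r\Big(q_r+\sum_{a\in S}q_a\Big)^{|S|-1}=q_r.$$
For $S=\emptyset$ there is one extension, and $q_r=1$. In both cases the extensions have total weight $P(\alpha)q_r$.

Since $g$ does not depend on $\alpha$, the family $\alpha$ has the same law under $\nu_A$ and $\nu_{A\cup\{v\}}$.

It remains to check the conditional law of $\omega_v$. If $S\neq\emptyset$, then $a^*$ is determined by $f$. Given $\alpha$ and $f$, the walk $\rho_{a^*}$ is therefore a random walk from $v$ conditioned to end in the block of $r$. If $S=\emptyset$, the fresh walk has this law too. By the last-visit decomposition, its part from the last visit to $v$ has probability proportional to its weight among the walks allowed for $\omega_v$. This is the conditional law required by $\nu_{A\cup\{v\}}$. ∎

## 4. A hierarchy of shortcuts

Let $\ell=\lceil\log_2n\rceil$ and $\sigma_j=n/2^j$. A *hierarchy* consists of:

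- sets $X_0=\emptyset,\ X_1,\dots,X_{\ell-1},\ X_\ell=V$, not necessarily nested;
- for each $j<\ell$ and $x\in V\setminus X_j$, a *cell* $\Gamma_j(x)$ with $x\in\Gamma_j(x)\subseteq V\setminus X_j$.

Many vertices may share one stored cell.

A walk from $z_0\in V\setminus X_j$ splits into *level-$j$ legs*. The leg starting at $z_i$ ends at the first subsequent vertex $z_{i+1}$ outside $\Gamma_j(z_i)$. The legs stop on reaching $X_j\cup\{r\}$. Define
$$\operatorname{cost}_j=\sum_{\text{legs }i}|\Gamma_j(z_i)|.$$

**Proposition 4.** In time $\widetilde O(n)$ one can construct a hierarchy that whp has the following properties, for some $\gamma=L^{O(1)}$ and all applicable $j$ and $x$.

- **(H1)** $|X_j|\le\gamma2^j$.
- **(H2)** $|\Gamma_j(x)|\le\gamma\sigma_j$ and $|\Gamma_j(x)\cap X_{j+1}|\le\gamma$.
- **(H3)** $\mathbb E_x[\operatorname{cost}_j]\le\gamma\sigma_j$.

The proof uses three lemmas. In each, both the time bound and the conclusion hold whp. Throughout, $\beta$ is a sufficiently large fixed polynomial in $L$.

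### 4.1 The diagonal of the Green function

The first lemma adapts the resistance sketch of [SS11]; compare the commute-time sketch of [CKP+16].

**Lemma 5.** Given $D\subseteq V$, all values $G_D(y,y)$ can be estimated within ten percent in time $\widetilde O(n)$.

*Proof.* Let $M=I-P_{D,D}$. One solve gives $\pi$ with $\|M^{\mathsf T}\pi-\mathbf 1\|_\infty\le1/2$. Then $1/2\le\pi_y\le2n\kappa$ for all $y$.

The matrix $F=\operatorname{diag}(\pi)M$ has nonpositive off-diagonal entries and nonnegative row and column sums. So $(F+F^{\mathsf T})/2$ is an undirected Laplacian plus a nonnegative diagonal matrix. It equals $R^{\mathsf T}R$ for an explicit matrix $R$ with $O(n)$ nonzero entries. Since $FG_De_y=\pi_ye_y$,
$$\|RG_De_y\|_2^2=(G_De_y)^{\mathsf T}F(G_De_y)=\pi_yG_D(y,y).$$
The square roots that scale the rows of $R$ are needed only to within one percent.

Let $\Pi$ be a normalized random sign matrix with $O(L)$ rows. By the Johnson–Lindenstrauss lemma [Ach03], whp it preserves the norms of all the vectors $RG_De_y$ within one percent. We compute $\Pi RG_D$ with $O(L)$ solves. The squared norms are at least $1/2$, so precision $2^{-O(L)}$ suffices. ∎

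### 4.2 A sparse cover

**Lemma 6.** Given $D\subseteq V$, one can find in time $\widetilde O(n)$ triples $(y_i,C_i,B_i)$ with $y_i\in B_i$ and $C_i\subseteq B_i\subseteq D$, such that the sets $C_i$ partition $D$ and:

- **(C1)** $H_{B_i}(x,y_i)\ge1/\beta$ for $x\in C_i$;
- **(C2)** $H_D(x,y_i)\ge1/\beta$ for $x\in B_i$;
- **(C3)** $G_{B_i}(y_i,y_i)\ge G_D(y_i,y_i)/\beta$;
- **(C4)** every vertex lies in at most $\beta$ of the sets $B_i$.

*Proof.* Put $\eta=1/(\ell+2)$ and $\varepsilon=\eta/8$. Maintain the set $U$ of unassigned vertices, initially $D$. Repeat the following three-step round until $U$ is empty.

*Step 1: choose centres.* Choose $p$ uniformly from $\{2^{-1},\dots,2^{-(\ell+1)}\}$. Put each vertex of $U$ in a set $N$ independently with probability $p$.

For $y\in N$, let $h_y(x)$ be the probability that the walk from $x$ reaches $N$ before leaving $D$, and first does so at $y$. Set $h_y=0$ outside $D$. Note that $\sum_yh_y(x)\le1$.

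*Step 2: find regions.* For every $y\in N$ we compute a set $B_y$ with
$$\{x:h_y(x)\ge3\varepsilon\}\subseteq B_y\subseteq\{x:h_y(x)\ge\varepsilon\}.\tag{2}$$
In particular, each vertex lies in at most $1/\varepsilon$ of these sets.

We use a count-min sketch [CM05]. Assign the members of $N$ independently and uniformly to $\lceil4/\varepsilon\rceil$ buckets. The sum of $h_y$ over a bucket is obtained by one solve on $D\setminus N$. For fixed $x$ and $y$, the sum for the bucket of $y$ exceeds $h_y(x)$ by a nonnegative amount with mean at most $\varepsilon/4$. Take the minimum over $O(L)$ independent repetitions, solving to error $\varepsilon/2$. Whp this gives estimates with $|\hat h_y(x)-h_y(x)|\le\varepsilon$ for all $x$ and $y$. Each estimate can be read in time $O(L)$.

Let $B_y$ be the set found by a backward search from $y$ through vertices of $D$ with $\hat h_y\ge2\varepsilon$. The second inclusion in (2) is immediate.

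For the first inclusion, let $h_y(x)\ge3\varepsilon$. Then $x$ has a path to $y$ inside $\{h_y\ge3\varepsilon\}$. Otherwise the walk from $x$ would have to leave this set before reaching $y$, and the Markov property would give $h_y(x)<3\varepsilon$. So the search finds $x$.

The searches together examine each arc at most $1/\varepsilon$ times.

*Step 3: test and assign.* One solve on $B_y$ gives $G_{B_y}(\cdot,y)$. Using this and Lemma 5, test the two quantities
$$G_{B_y}(y,y)/G_D(y,y)\qquad\text{and}\qquad H_{B_y}(x,y)$$
for each $x\in U\cap B_y$. Accept the pair $(x,y)$ if both are at least $4\varepsilon$, and reject it if either is below $\varepsilon$. In the remaining cases either answer is allowed.

Assign each $x$ that has an accepted pair to one such $y$, and remove it from $U$. For each $y$ that receives a nonempty set $C_y$ of vertices, output $(y,C_y,B_y)$.

*Analysis.* A round takes time $\widetilde O(n)$, and its triples satisfy (C1)–(C3). We now bound the number of rounds by ball growing. For $y\in U$ and $1\le k\le\ell+1$, put
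$$O_k=\{x\in D:H_D(x,y)\ge1-k\eta\}.$$
These nested sets contain $y$, and $|U|\le2^\ell$. So some $k\le\ell$ satisfies
$$d:=|U\cap O_{k+1}|\le2|U\cap O_k|.$$

Let $x\in O_k$. Stopping the walk when it leaves $O_{k+1}$ gives
$$1-k\eta\le H_D(x,y)\le H_{O_{k+1}}(x,y)+1-(k+1)\eta.$$
Hence $H_{O_{k+1}}(x,y)\ge\eta$. Also, (1) gives $G_{O_k}(y,y)\ge\eta\,G_D(y,y)$.

Call $y$ *isolated* if $N\cap O_{k+1}=\{y\}$. One of the possible values of $p$ lies in $(\frac1{4d},\frac1{2d}]$. So $y$ is isolated with probability at least $1/(8d(\ell+1))$.

Suppose $y$ is isolated. Then $h_y\ge\eta=8\varepsilon$ on $O_k$, so $O_k\subseteq B_y$ and $G_{B_y}(y,y)\ge8\varepsilon G_D(y,y)$. Since $h_y<3\varepsilon$ outside $B_y$, every $x\in O_k$ satisfies
$$H_{B_y}(x,y)\ge h_y(x)-3\varepsilon\ge5\varepsilon.$$
Thus at least $d/2$ pairs $(x,y)$ are accepted.

Each $x$ belongs to at most $1/\varepsilon$ accepted pairs. Up to the negligible probability that an estimate fails, a round therefore removes at least $\varepsilon|U|/(16(\ell+1))$ vertices in expectation. Whp $U$ is empty after $O(L^3)$ rounds. This proves the time bound, and gives (C4) with overlap $O(L^4)$. ∎

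### 4.3 Removing hubs

**Lemma 7.** Let $\mu:V\to[0,2]$ have total mass $\mu(V)\ge1$. In time $\widetilde O(n)$ one can find $K\subseteq V$ with $|K|\le\beta\mu(V)$ such that, for $D=V\setminus K$,
$$\operatorname{load}(y):=\sum_{x\in D}\mu(x)H_D(x,y)\le1\qquad\text{for all }y\in D.$$

*Proof.* We have $\operatorname{load}(y)=(G_D^{\mathsf T}\mu)(y)/G_D(y,y)$. So Lemma 5 and one solve let us flag all vertices of load greater than $1$, while flagging none of load at most $1/2$.

Start with $K=\emptyset$ and $Q=V$. While $Q$ is nonempty, add each member of $Q$ to $K$ independently with probability $p=\min(1,4\mu(V)/|Q|)$. Then recompute the flags, and replace $Q$ by the flagged members of $Q\setminus K$. Loads only decrease as $K$ grows, so the conclusion holds on termination.

If $p=1$ the process ends. Otherwise fix a trajectory. The expected number of distinct members of $Q$ that it visits before meeting the new $K$ is at most $\sum_{i\ge1}(1-p)^i\le1/p$. So the expected total load of $Q\setminus K$ is at most $\mu(V)/p=|Q|/4$. The next $Q$ therefore has expected size at most $|Q|/2$.

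Whp there are $O(L)$ rounds. By a Chernoff bound, whp each adds $O(\mu(V)+L)$ vertices to $K$. ∎

### 4.4 Proof of Proposition 4

Set $X_\ell=V$, and construct the levels in the order $j=\ell-1,\dots,1$ as follows.

1. Apply Lemma 7 to $\displaystyle\mu(x)=\frac1{\sigma_j}+\frac{\mathbf 1[x\in X_{j+1}]}{4\beta}$, obtaining $K$.
2. Apply Lemma 6 to $D=V\setminus K$.
3. Mark each index $i$ independently with probability $p_i=|B_i|/(\beta\sigma_j)$.
4. Let $X_j=K\cup\{y_i:i\text{ is marked}\}$. For $x\in C_i\setminus X_j$, let $\Gamma_j(x)=B_i\setminus X_j$.

At level $0$, take $X_0=\emptyset$ and $\Gamma_0(x)=V$.

If the construction exceeds its time budget or cannot be completed, output the trivial hierarchy, with $X_j=\emptyset$ and $\Gamma_j(x)=V$ for all $j<\ell$. The output is thus always a hierarchy.

**(H2).** By (C2), $\mu(B_i)\le\beta\operatorname{load}(y_i)\le\beta$. Hence $|B_i|\le\beta\sigma_j$ and $|B_i\cap X_{j+1}|\le4\beta^2$. In particular $p_i\le1$.

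**(H1).** By (C4), $\sum_ip_i\le2^j$, so whp at most $\beta2^j$ indices are marked. Also $|K|\le\beta2^j+|X_{j+1}|/4$. Downward induction from $|X_\ell|\le2^\ell$ gives $|X_j|\le4\beta2^j$.

This also proves (H2) at level $0$. Property (H3) at level $0$ holds because there is a single leg.

**(H3).** Fix $j\ge1$. Let $T$ be the hitting time of $X_j\cup\{r\}$, and put
$$\xi=\sum_ip_i\,\mathbf 1[\text{the walk visits }y_i\text{ strictly before }T].$$

Fix a trajectory to $r$, and order the indices by the first visit to their centres. The indices counted in $\xi$ form an unmarked initial segment of this order. If $\xi>\lambda$, then the shortest initial segment with $\sum p_i>\lambda$ is unmarked. This has probability at most $e^{-\lambda}$, so $\mathbb E_{\rm marks}\,e^{\xi/2}\le2$.

Averaging over trajectories from $x$ and applying Jensen's inequality gives $\mathbb E_{\rm marks}\exp(\mathbb E_x[\xi]/2)\le2$. By Markov's inequality and a union bound, whp over the marks,
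$$\mathbb E_x[\xi]=O(L)\qquad\text{for all }x.\tag{3}$$

Fix such marks, and a start $x\notin X_j$. A leg has *type $i$* if it starts in $C_i$. Let $n_i$ be the number of legs of type $i$. Let $n_i'$ be the number of these that visit $y_i$ strictly before their end.

By (C1), from the start of a leg of type $i$ the walk reaches $y_i$ before leaving $B_i$ with conditional probability at least $1/\beta$. On that event, either the leg is counted by $n_i'$, or it ends in $X_j$ and is the last leg. Thus
$$\mathbb E_x[n_i]\le\beta\big(\mathbb E_x[n_i']+\Pr_x[\text{the last leg has type }i]\big).$$

Between visits to $y_i$ in two different legs of type $i$, the walk leaves $B_i$ and returns to $y_i$ without leaving $D$. By (1) and (C3), each further return of this kind has conditional probability at most $1-1/\beta$. Thus
$$\mathbb E_x[n_i']\le\beta\Pr_x[\text{the walk visits }y_i\text{ strictly before }T].$$

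Multiply by $|B_i|=\beta\sigma_jp_i\le\beta\sigma_j$ and sum over $i$. By (3),
$$\mathbb E_x[\operatorname{cost}_j]\le\beta^3\sigma_j\,\mathbb E_x[\xi]+\beta^2\sigma_j=\widetilde O(\sigma_j).\qquad∎$$

## 5. The sampler

Construct a hierarchy and fix it. We insert the vertices of $X_1$, then the new vertices of $X_2$, and so on, using the order of $V$ within each set. By Lemma 3, this produces a random arborescence. We now perform the insertions without writing down the walks.

### 5.1 Pieces

A *piece* is a triple $(s,D,t)$ with $D\subseteq V$ and $t\notin D$. It represents an unrevealed walk from $s$ to $t$, of positive length, whose interior vertices lie in $D$. We call $D$ its *domain* and $1+|D|$ its *size*. The total weight of such walks is
$$W(s,D,t)=P(s,t)+P_{s,D}\,G_D\,P_{D,t}.$$
Out-degrees are at most two. So one solve on $D$ gives all the values $W(s,D,\cdot)$, and one solve gives $W(\cdot,D,t)$ on $D\cup\{s\}$.

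Each $\omega_a$ is stored as a list of consecutive pieces with domains disjoint from $A$. The invariant is:

> **(I)** Given everything revealed so far, the walks represented by the current pieces are independent. Each has probability proportional to its weight among the walks allowed by its piece.

We use two ways of revealing information about a piece $(s,D,t)$.

**Cut by a set $\Gamma$.** Reveal the first vertex $u$, after time zero, that lies outside $D\cap\Gamma$.

- With probability $W(s,D\cap\Gamma,t)/W(s,D,t)$, we have $u=t$. Replace the piece by $(s,D\cap\Gamma,t)$.
- Each $u\in D\setminus\Gamma$ has probability $W(s,D\cap\Gamma,u)\,W(u,D,t)/W(s,D,t)$. Replace the piece by $(s,D\cap\Gamma,u)$ followed by the *remainder* $(u,D,t)$.

**Expose a vertex $v\in D$.** Reveal whether $v$ is an interior vertex of the walk. Write $D'=D\setminus\{v\}$.

- With probability $W(s,D',t)/W(s,D,t)$, it is not. Replace the piece by $(s,D',t)$.
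- Otherwise, split the walk at its first and last interior visits to $v$. Keep the pieces $(s,D',v)$ and $(v,D',t)$, and discard the closed walk between them.

For each outcome, the compatible walks decompose uniquely into parts that can be chosen independently, and weights multiply. So both operations preserve (I).

### 5.2 The algorithm

Start with $A=\emptyset$, and perform phases $j=0,\dots,\ell-1$. At the start of phase $j$ we have $A=X_0\cup\dots\cup X_j$. The phase has two parts.

**(a) Refinement.** Process each $\omega_a$ from left to right, keeping an active set $\Gamma$ that is initially empty. Repeat the following until the end of $\omega_a$.

1. Cut the current piece by $\Gamma$, revealing a vertex $u$.
2. Move to the remainder if there is one, and otherwise to the next piece.
3. If $u\notin\Gamma$ and $\omega_a$ has not ended, set $\Gamma=\Gamma_j(u)$.

The active set is kept across the boundaries of old pieces. So refinement reveals the first step of $\omega_a$, and then superimposes the level-$j$ legs of the rest of $\omega_a$ on its old pieces. Afterwards every nonempty domain lies inside a level-$j$ cell.

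**(b) Insertions.** For each $v\in X_{j+1}\setminus A$ in order, do the following.

1. Expose $v$ in every piece whose domain contains it. Now $S$ is the set of $a$ whose list has a piece ending at $v$.
2. If $S=\emptyset$, generate the fresh walk as a list of pieces. Start at $z=v$. While $z\notin A\cup\{r\}$, put $D=\Gamma_j(z)\setminus A$, choose $u\notin D$ with probability $W(z,D,u)$, append $(z,D,u)$, and set $z=u$. Then expose $v$ in each new piece whose domain contains it.
3. Complete Insert$(v)$ by splitting the lists at first and last visits to $v$, and add $v$ to $A$.

At the end $A=V$, so each walk is a single arc. Output these arcs.

### 5.3 Correctness

Take independent random walks $Y^v$, $v\in V$, each running from $v$ to $r$. Run the process of Section 3, using an initial segment of $Y^v$ if Insert$(v)$ needs a fresh walk.

Every cut and exposure can be answered by inspecting these walks. By (I) and induction, these answers have exactly the law used by the algorithm. A closed walk discarded by an exposure lies between two visits to $v$, so Insert$(v)$ would discard it too.

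We may therefore couple the algorithm with the process of Section 3 so that their outputs agree. By Lemma 3, **the output has exactly the required law, for every hierarchy.**

Under this coupling, the current pieces always represent segments of the walks $Y^v$, and no step of any $Y^v$ belongs to two current pieces.

## 6. Running time

We first count the sizes of the linear systems, and then account for precision. Make the following charges.

- At the start of each refinement, charge each old piece its size. This pays for the vector $W(\cdot,D,t)$, which all of its remainders share.
- Charge a cut $1+\min(|D|,|\Gamma|)$. This pays for finding $D\cap\Gamma$ by scanning the smaller set, and for a solve on $D\cap\Gamma$.
- Charge an exposure the size of its piece.
- Charge a piece of a fresh walk $1+|\Gamma_j(z)|$.

Let $\Psi$ be the total charge.

**Bookkeeping.** Store cells and domains as dictionaries. A remainder reuses the dictionary of its piece. Store each list of pieces as a balanced tree. For each vertex, list the pieces that end at it or contain it in their domain, and rebuild these lists after each refinement.

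Store the pointers $a\mapsto\operatorname{end}(\omega_a)$ in a dynamic forest [ST83]. After the pointers of $S$ are removed, $|S|$ root queries give the map $f$ of Lemma 3, and hence $a^*$.

Inspecting a piece when its endpoint is inserted, and discarding a piece, are paid for by the operation that created it. So all bookkeeping costs $O(\Psi\log(n+\Psi))$.

Let $\Lambda$ be the total length of the walks $Y^v$. Then $\mathbb E\Lambda\le n\kappa$. From any vertex, the walk reaches $r$ within $2\kappa$ steps with probability at least $1/2$. Hence $\mathbb E\Lambda^4=O((n\kappa)^4)$.

**Lemma 8.** Whp $\Psi=\widetilde O(n)$. Moreover, $\mathbb E\Psi^2=\widetilde O(n^2)$.

*Proof.* Suppose that (H1)–(H3) hold. Let $Z_j$ be the maximum of $\operatorname{cost}_j$ over all suffixes of the walks $Y^v$ that start in $V\setminus X_j$, or zero if there are none.

Group consecutive legs into blocks, closing a block when its cost exceeds $2\gamma\sigma_j$. By (H2), a block costs at most $3\gamma\sigma_j$. By (H3) and the strong Markov property, each further block is closed with conditional probability at most $1/2$. Hence $\Pr_x[\operatorname{cost}_j>3k\gamma\sigma_j]\le2^{-k}$. Summing over starting times, and using the Markov property at each, gives
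$$\Pr[Z_j>3k\gamma\sigma_j]\le n\kappa\,2^{-k}.$$
So whp $Z_j=\widetilde O(\sigma_j)$ for all $j$. Assume this too.

Let $\Phi_j$ be the total size of the pieces at the start of phase $j$, so $\Phi_0=0$.

*Refinement.* Each cut finishes an old piece, a leg, or the first step of some $\omega_a$. Its charge is at most the size of that old piece, at most $2|\Gamma|$, or equal to $1$, respectively. The legs of one $\omega_a$ have total cost at most $Z_j$. By (H1), $|A|\le\gamma2^{j+1}$. So the total charge of the cuts is at most
$$\Phi_j':=\Phi_j+|A|(1+2Z_j)=\Phi_j+\widetilde O(n).$$
Each piece present after refinement has size at most the charge of the cut that made it. So their total size is also at most $\Phi_j'$.

*Insertions.* A fresh walk has total charge and total size at most $2Z_j$.

When an exposure replaces a piece, regard the first resulting piece as the same piece with a smaller domain. The second piece $(v,D',t)$ survives the insertion only if it is the first piece of $\omega_v$. This happens at most once per insertion, and we then regard it as a new piece. Its size is at most $1+\gamma\sigma_j$.

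So the pieces present after refinement, together with all new pieces, have total initial size at most
$$\Phi_j'':=\Phi_j'+|X_{j+1}|\,(2Z_j+1+\gamma\sigma_j)=\Phi_j+\widetilde O(n).$$
Each exposure removes a vertex of $X_{j+1}$ from a domain that lies inside a level-$j$ cell. By (H2), each piece is exposed at most $\gamma$ times in the phase. The exposures are therefore charged at most $\gamma\Phi_j''$ in total.

Finally, $\Phi_{j+1}\le\Phi_j''=\Phi_j+\widetilde O(n)$. There are $\ell\le L$ phases, so $\Psi=\widetilde O(n)$.

*The second moment.* For any hierarchy and any outcome, at most $\Lambda$ pieces exist at one time. Each of the $n+\ell$ insertions and refinements is then charged $O(n\Lambda)$. So $\Psi=O(n^2\Lambda)$ always, and $\mathbb E\Psi^4\le2^{O(L)}$. Make the failure probability of the assumptions above $2^{-cL}$ for a sufficiently large constant $c$. By Cauchy–Schwarz, the failure event contributes $O(1)$ to $\mathbb E\Psi^2$. ∎

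### Exact choices from approximate solves

Each random choice in Section 5 has at most $n+1$ outcomes. Their weights are values of $W$, or products or differences of two such values. The total weight $W_0$ is either $1$ or the weight of a piece, possibly a remainder.

Draw a uniform $\theta\in[0,1]$, revealing its bits as needed. List the outcomes in a fixed order, and select the one whose interval of partial sums contains $\theta W_0$. To find it, compute $\theta$ and the weights to error $O(2^{-k})$ for $k=L,2L,4L,\dots$, until the error bounds determine the answer. A shared vector $W(\cdot,D,t)$ is recomputed only when higher precision is first needed.

The choice is exact, and its outcome does not depend on the solver's randomness. Let $\delta$ be the distance from $\theta$ to the nearest normalized partial sum, including $0$ and $1$. The procedure stops with
$$k=O\big(L+\log(1/W_0)+\log(1/\delta)\big).$$

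Let $W_{\min}$ be the least weight of any piece that occurs in the run. Let $\delta_{\min}$ be the least value of $\delta$ in the run.

**Lemma 9.** For every hierarchy and every $\lambda>0$,
$$\Pr[W_{\min}<2^{-\lambda}]\le2^{O(L^2)-\lambda},\qquad\Pr[\delta_{\min}<2^{-\lambda}]\le2^{O(L)-\lambda}.$$

*Proof.* Every nonempty domain is an intersection of cells from distinct levels, minus an initial segment of the insertion order. There are at most $n$ cells at each level. So all pieces come from a list of $2^{O(L^2)}$ triples that is determined by the hierarchy.

A piece $(s,D,t)$ can occur only if some $Y^v$ has a segment of that form. The walks $Y^v$ make at most $n\kappa$ visits to $s$ in expectation. By the Markov property, the expected number of such segments is at most $n\kappa\,W(s,D,t)$. A union bound over the list proves the first inequality.

For each choice, $\delta<2^{-\lambda}$ has conditional probability $O(n2^{-\lambda})$. The expected number of choices is at most $\mathbb E\Psi=O(n^2\,\mathbb E\Lambda)\le2^{O(L)}$. This proves the second inequality. ∎

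**Proof of Theorem 1.** Section 5.3 proves exactness. The hierarchy takes time $\widetilde O(n)$ to construct. Put
$$k^*=L+\log\Psi+\log(1/W_{\min})+\log(1/\delta_{\min}).$$
Averaged over the solver's randomness, the remaining time is at most $\Psi\cdot(k^*)^{O(1)}$. By Lemma 9 and the bound $\mathbb E\Psi\le2^{O(L)}$, every fixed moment of $k^*$ is $L^{O(1)}$. Cauchy–Schwarz and Lemma 8 now give expected time $\widetilde O(n)$. By Section 2, this is $m\log^{O(1)}(2m\tau)$. ∎

## 7. Proof of Corollary 2

**Part 2.** In a strongly connected weighted Eulerian digraph, the stationary probability of $u$ is $d(u)/w(E)$. Here $d(u)$ is the weighted out-degree and $w(E)$ is the total weight. The expected return time to $u$ is therefore $w(E)/d(u)$.

Conditioning on the first step shows that, for each arc $e$ from $u$ to $v$, the expected hitting time from $v$ to $u$ is at most $w(E)/w(e)$. Summing along a directed path from $r$ to any vertex gives
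$$\tau\le m^2\,w_{\max}/w_{\min}.$$
Now apply Theorem 1. For an undirected graph, replace each edge by two opposite arcs. This gives a weight-preserving bijection between spanning trees and arborescences rooted at $r$.

**Part 1.** Fix an arc $e_0$, and let $r$ be its tail. The BEST bijection [AB51] identifies the Eulerian tours that start with $e_0$ with the following data:

- an arborescence rooted at $r$;
- at each $v\ne r$, an ordering of the outgoing arcs in which the arborescence arc comes last;
- at $r$, an ordering of the outgoing arcs in which $e_0$ comes first.

The tour always leaves a vertex by its first unused arc. The number of choices of orderings does not depend on the arborescence. So a uniform arborescence from Part 2, together with independent uniform orderings, gives a uniform tour in $\widetilde O(m)$ further expected time.

**Part 3.** By Wilson's theorem [Wil96], the path from a given vertex to $r$ in a random arborescence has the law of the loop-erased random walk from that vertex to $r$. ∎
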